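# Partial regularity of perimeter minimizers in the Heisenberg groups $\mathbb H^n$, $n\ge 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove De Giorgi's regularity theorem for minimizers of the horizontal perimeter in $\mathbb H^n$, $n\ge2$, with no a priori regularity assumption. The reduced boundary is a $C^\infty$ hypersurface. The rest of the boundary is closed and has codimension at least $3-\frac2{n+1}$ in the boundary. Minimizers also have locally finite Euclidean perimeter. The last two statements come from a second-variation estimate that is uniform in the Riemannian approximation.

## 1. Introduction

Write points of $\mathbb H^n$ as $p=(s,w)$, with $s\in\mathbb R$ and $w=(y,x_2,y_2,\dots,x_n,y_n,t)\in\mathbb W=\mathbb R^{2n}$. The group law adds all coordinates except the last, which is $t+t'+sy'+\frac12\sum_{j\ge2}(x_jy_j'-y_jx_j')$. The left-invariant horizontal fields are
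$$X_1=\partial_s,\quad Y_1=\partial_y+s\partial_t,\quad X_j=\partial_{x_j}-\tfrac12y_j\partial_t,\quad Y_j=\partial_{y_j}+\tfrac12x_j\partial_t\quad(j\ge2),$$
and $[X_j,Y_j]=T:=\partial_t$. The dilation $\Lambda_r$ multiplies $t$ by $r^2$ and the other coordinates by $r$. Balls $B_r(p)$, Hausdorff measures and dimensions refer to the Carnot–Carathéodory distance $d_c$ unless stated otherwise. We put $B_r=B_r(0)$, and $D_r$ is the Euclidean ball of radius $r$ about $0$ in $\mathbb W$.

A set $E$ has locally finite perimeter in an open set $\Omega$ if $D_H\chi_E=(X_1\chi_E,\dots,Y_n\chi_E)$ is a Radon measure there. We write $D_H\chi_E=-\nu_E\mu_E$ with $|\nu_E|=1$. It is a *minimizer in* $\Omega$ if $\mu_E(U)\le\mu_F(U)$ whenever $U$ is open and $E\triangle F\Subset U\Subset\Omega$. We always use the open representative described in (F1) below. Let $\partial^*E$ be the reduced boundary in $\Omega$, in the sense of [FSS], and put
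$$\operatorname{Sing}E=(\partial E\cap\Omega)\setminus\partial^*E.$$

### Previous results

The regularity of minimizers is a basic open problem of sub-Riemannian geometric measure theory; see [M1, MS, Y]. For general minimizers and $n\ge2$, the following steps were known.

- Franchi, Serapioni and Serra Cassano [FSS] proved that $\partial^*E$ is intrinsically rectifiable. Density estimates give $\mathcal H^{2n+1}(\operatorname{Sing}E)=0$, where $2n+1$ is the dimension of $\partial E$.
- Monti [M1] and Monti–Stefani [MS] proved Lipschitz approximation theorems, extended to other groups in [PSV]. Monti and Vittone [MV] proved a height estimate.
- Monti [M2] obtained a harmonic blow-up under a stronger notion of minimality. Yu [Y] corrected the limit equation that contact variations give.

Smoothness was known under a priori hypotheses. In particular, Capogna, Citti and Manfredini [CCM] proved it for Euclidean Lipschitz intrinsic graphs that are vanishing-viscosity solutions. The recent proof of Pansu's conjecture by Chen, Kao and Lien [CKL1] classifies isoperimetric sets by a global argument and does not treat local minimizers. As far as I know, a general minimizer was not known to have a single point near which its boundary is $C^1$.

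### New results

**Theorem 1.** *Let $n\ge2$ and let $E$ be a minimizer in $\Omega\subset\mathbb H^n$.*

1. *$\partial^*E$ is relatively open in $\partial E\cap\Omega$. It is an embedded $C^\infty$ hypersurface, in the Euclidean sense, without characteristic points.*
2. *$\dim\operatorname{Sing}E\le 2n-2+\frac2{n+1}$.*
3. *$E$ has locally finite Euclidean perimeter in $\Omega$.*

Theorem 1 follows from two independent results.

**Theorem 2.** *Let $n\ge2$, let $1\le\beta<3-\frac2{n+1}$, and let $E$ be a minimizer in $\Omega$. Then $T\chi_E=\Theta_E\,\mu_E$ for a function $\Theta_E$ satisfying*
$$\int_{B_r(p)}|\Theta_E|^\beta\,d\mu_E\le C(n,\beta)\,r^{2n+1-\beta}\qquad\text{whenever }B_{4r}(p)\subset\Omega.$$

**Theorem 3.** *For $n\ge2$ there are $a,\delta_0>0$ with the following property. If $E$ is a minimizer in $B_1$ and*
$$\{s<-\delta_0\}\cap B_1\subset E\cap B_1\subset\{s\le\delta_0\},$$
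*then $\partial E\cap((-a,a)\times D_a)$ is the graph $s=\varphi(w)$ of a function $\varphi\in C^\infty(D_a)$.*

The restriction $n\ge2$ is necessary. In $\mathbb H^1$, for any $1$-Lipschitz $G$, the set $\{t<G(y)\}$ has constant normal $Y_1$ in $\{s>1\}$ and so is a minimizer there (compare [R]).

The singular set includes the characteristic points and can be nonempty. Writing $x_1=s$, the set $\{t+\frac12\sum_{j\ge2}x_jy_j<0\}$ is calibrated by $\sum_j x_jY_j/|x|$, and its singular set has dimension $n$. I do not know the optimal bound in Theorem 1(2).

### Method and credit

Theorem 2 uses the idea of Massenz, Monti and Pozuelo [MMP]. One estimates the second variation in the Riemannian metrics $g_\varepsilon$ uniformly in $\varepsilon$, which is possible because the terms of order $\varepsilon^{-2}$ in $|A|^2+\operatorname{Ric}(N,N)$ cancel ([MMP, Theorem 7.4]; see also [PV]). We show that, for $n\ge2$, what survives the cancellation is coercive on a suitable convex function of the vertical component of the normal. In the dimension estimate, this bound takes the place of a monotonicity formula.

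Test functions depending on that component were used for isoperimetric problems in [CKL2, EM]. A smooth weight that selects a given minimizer was used in [CKL1].

Theorem 3 follows Savin's improvement-of-flatness scheme [S]. We prove the required Harnack inequality by De Giorgi's level-set iteration [DG], using isoperimetric inequalities on slices in the spirit of [MV]. Competitors are obtained only by cutting $E$ with smooth sets. This avoids non-contact flows, which need not preserve finiteness of the horizontal perimeter.

## 2. Standard facts

**(F1) Density estimates** [MV, Appendix A]. A minimizer has a representative such that $E\cap\Omega$ is open and $\partial E\cap\Omega=\operatorname{spt}\mu_E$. If $p\in\partial E$ and $B_{2r}(p)\subset\Omega$, then
$$\min\{|B_r(p)\cap E|,\,|B_r(p)\setminus E|\}\ge cr^{2n+2},\qquad \mu_E(B_r(p))\le Cr^{2n+1}.$$
In particular $|\partial E\cap\Omega|=0$, and $\Omega\setminus\overline E$ is a minimizer with the same boundary in $\Omega$.

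**(F2) Compactness** [GN], [MV, Appendix A]. Sets of locally bounded perimeter are precompact in $L^1_{\rm loc}$, and perimeter is lower semicontinuous. If minimizers $E_j$ converge to $E$, then $E$ is a minimizer. By (F1), any compact subset of $E\cap\Omega$ lies in $E_j$ for large $j$, and any compact subset of $\Omega\setminus\overline E$ misses $\overline{E_j}$ for large $j$.

**(F3) Blow-up** [FSS]. The measure $\mu_E$ is concentrated on $\partial^*E$. For $p\in\partial^*E$, the sets $\Lambda_{1/r}(p^{-1}E)$ converge in $L^1_{\rm loc}$, as $r\to0$, to a vertical half-space. An isometric automorphism maps this half-space to $\{s<0\}$.

**(F4) Mollification.** Group convolution on the left with a smooth approximate identity, written $f\mapsto f^{(\tau)}$, commutes with left-invariant fields. Hence $|\nabla_H\chi_E^{(\tau)}|\le\mu_E^{(\tau)}$.

**(F5) The limit operator** [BLU, Chapters 5 and 7]. For $n\ge2$,
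$$\Delta_0=\partial_y^2+\sum_{j\ge2}(X_j^2+Y_j^2)$$
is a sub-Laplacian on $\mathbb W=\mathbb R\times\mathbb H^{n-1}$. By Hörmander's theorem, solutions of $\Delta_0\phi=0$ are smooth, with interior bounds for all derivatives in terms of $\sup|\phi|$. By Bony's theorem, there is a basis of open sets on which the Dirichlet problem is solvable for all continuous data.

## 3. The uniform second-variation estimate

Let $g_\varepsilon$ be the metric for which $X_j$, $Y_j$ and $\xi=\varepsilon T$ are orthonormal, and put $\sigma=1/(2\varepsilon)$. Define $JX_j=-Y_j$, $JY_j=X_j$, $J\xi=0$. The field $\xi$ is Killing. The Koszul formula gives, for unit $N$,
$$\nabla_U\xi=\sigma JU,\qquad \operatorname{Ric}(N,N)=(2n+2)\sigma^2\langle N,\xi\rangle^2-2\sigma^2.$$
For a hypersurface with unit normal $N$ and second fundamental form $A(U,V)=\langle\nabla_UN,V\rangle$, set
$$\alpha=\sigma\langle N,\xi\rangle=\tfrac12\langle N,T\rangle,\qquad \mathcal Q=|A|^2+\operatorname{Ric}(N,N).$$
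On functions, $\nabla$ and $\Delta$ denote the gradient and Laplacian of the hypersurface.

**Lemma 3.1 (cancellation).** *For every smooth hypersurface, every $\varepsilon>0$ and every $\gamma\in(0,2]$,*
$$\mathcal Q+\gamma\frac{|\nabla\alpha|^2}{1+\alpha^2}\ \ge\ (2n+2)\alpha^2-\frac4\gamma(1+\alpha^2).$$

*Proof.* Let $v=\langle N,\xi\rangle$ and $b=\sqrt{1-v^2}$. If $b=0$, then $\mathcal Q\ge2n\alpha^2$, which suffices.

If $b>0$, then $Z=JN/b$ and $V=(\xi-vN)/b$ are orthonormal tangent vectors, and
$$Zv=bA(Z,V)+\sigma\langle N,JZ\rangle=b\,(A(Z,V)-\sigma).$$
With $x=Z\alpha/b$, this reads $A(Z,V)=\sigma+x/\sigma$. Since $|A|^2\ge2A(Z,V)^2$, the terms $\pm2\sigma^2$ cancel:
$$\mathcal Q\ge(2n+2)\alpha^2+4x+2x^2/\sigma^2.$$
Now $2/\sigma^2\ge\gamma v^2/(1+\alpha^2)$ and $|\nabla\alpha|^2\ge b^2x^2$. So the left side of the claim is at least
$$(2n+2)\alpha^2+4x+\frac{\gamma x^2}{1+\alpha^2}.$$
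Minimizing in $x$ finishes the proof. ∎

Let $\mu^\varepsilon_F$ be the total variation of $(D_H\chi_F,\varepsilon T\chi_F)$. This is $\varepsilon$ times the $g_\varepsilon$-perimeter, just as Lebesgue measure is $\varepsilon$ times the $g_\varepsilon$-volume. We have
$$\mu_F\le\mu_F^\varepsilon,\qquad |T\chi_F|=2|\alpha|\,\mu_F^\varepsilon.\tag{3.1}$$

**Lemma 3.2.** *Let $2<\beta<3-\frac2{n+1}$ and $0<\varepsilon\le1$. Let $g$ be smooth with $|\nabla_Hg|+|Tg|\le1$. If $F$ minimizes $\mu_F^\varepsilon(B_2)+\int_{F\cap B_2}g$ under compactly supported perturbations in $B_2$, then*
$$\int_{B_1}|\alpha|^\beta\,d\mu^\varepsilon_F\le C(n,\beta)\,\mu^\varepsilon_F(B_2).$$

*Proof.* By the classical Riemannian regularity theory, the boundary of $F$ in $B_2$ is a smooth hypersurface $\Sigma$ outside a closed set of Euclidean dimension at most $2n-7$. That set has zero $W^{1,2}$-capacity in the boundary. See [Ma, Part III], and [CKL1, §4] for this setting.

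With the outer normal, the mean curvature of $\Sigma$ is $H=-g$. The second variation is $-\int\phi L\phi\ge0$, where
$$L=\Delta+\mathcal Q-\partial_Ng.$$
For the Killing field $K=T/2$ we have $(\Delta+\mathcal Q)\langle K,N\rangle=K^\top H$. Hence $L\alpha=-\frac12Tg$.

Put $\gamma=3-\beta\in(\frac2{n+1},1)$. Define $\Psi$ by
$$\Psi(0)=1,\qquad\Psi'(0)=0,\qquad\Psi''(x)=\gamma(1+x^2)^{-1-\gamma/2}.$$
Then $\Psi-x\Psi'=(1+x^2)^{-\gamma/2}$, the derivative $\Psi'$ is bounded, and $\Psi$ is comparable to $(1+x^2)^{1/2}$. Writing $\Psi=\Psi(\alpha)$, we get
$$L\Psi=(1+\alpha^2)^{-\gamma/2}\Big(\mathcal Q+\gamma\frac{|\nabla\alpha|^2}{1+\alpha^2}-\partial_Ng\Big)-\tfrac12\Psi'\,Tg.$$
We have $|\partial_Ng|\le1$ and $2n+2-4/\gamma>0$. Lemma 3.1 therefore gives
$$\Psi L\Psi\ge c\Psi^\beta-C,$$
with $c,C>0$ depending only on $n$ and $\beta$.

Stability with $\phi=\zeta\Psi$ says that $\int\zeta^2\Psi L\Psi\le\int\Psi^2|\nabla\zeta|^2$. Thus
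$$c\int\zeta^2\Psi^\beta\,d\mu_F^\varepsilon\le\int\big(\Psi^2|\nabla\zeta|^2+C\zeta^2\big)\,d\mu_F^\varepsilon$$
for $\zeta\in C^1_c(\Sigma)$. For fixed $\varepsilon$ the function $\Psi(\alpha)$ is bounded. By the capacity statement, the inequality extends to all $\zeta\in C_c^1(B_2)$.

Take $\zeta=\zeta_0^{\beta/(\beta-2)}$, where $\zeta_0$ is a fixed cutoff equal to $1$ on $B_1$. The $g_\varepsilon$-gradient of $\zeta_0$ is bounded uniformly for $\varepsilon\le1$, so
$$\Psi^2|\nabla\zeta|^2\le C(\zeta^2\Psi^\beta)^{2/\beta}.$$
Since $\beta>2$, Young's inequality absorbs this term. ∎

**Proof of Theorem 2.** By Hölder's inequality and (F1), we may assume $\beta>2$. This range is nonempty because $n\ge2$. By translation and dilation, assume $p=0$ and $r=1$. Choose $U=B_R$ with $2<R<3$ and $\mu_E(\partial U)=0$. By (F1), $\mu_E(U)\le C$.

Apply the coarea formula and Sard's theorem to the mollifications in (F4). This gives sets $G_j$, smooth near $\overline U$, with $G_j\to E$ in $L^1(U)$ and $\mu_{G_j}(U)\to\mu_E(U)$. Choose $\varepsilon_j\to0$ so fast that $\mu_{G_j}^{\varepsilon_j}(U)\to\mu_E(U)$.

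Choose a smooth $g$ with $|\nabla_Hg|+|Tg|\le1$ that is negative on the open set $E\cap U$ and positive on the open set $U\setminus\overline E$. Let $F_j$ minimize
$$\mu_F^{\varepsilon_j}(U)+\int_{F\cap U}g$$
among sets equal to $G_j$ on $U\setminus B_2$. A subsequence converges in $L^1(U)$ to a set $F$ that equals $E$ on $U\setminus B_2$. Comparison with $G_j$ gives
$$\mu_F(U)+\int_{F\cap U}g\le\mu_E(U)+\int_{E\cap U}g.$$
Since $\mu_E(U)\le\mu_F(U)$, we get $\int_{(E\triangle F)\cap U}|g|\le0$. As $|\partial E\cap U|=0$, it follows that $F=E$ almost everywhere in $U$.

The same comparison now gives $\limsup\mu_{F_j}^{\varepsilon_j}(U)\le\mu_E(U)$. With lower semicontinuity, this yields $\mu_{F_j}^{\varepsilon_j}\rightharpoonup\mu_E$ in $U$. For $\zeta\in C_c^1(B_1)$, (3.1), Hölder's inequality and Lemma 3.2 give
$$\Big|\int_ET\zeta\Big|\le\limsup_j\,2\int|\zeta||\alpha_j|\,d\mu_{F_j}^{\varepsilon_j}\le C\|\zeta\|_{L^{\beta/(\beta-1)}(\mu_E)}.$$
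The theorem follows by duality. ∎

## 4. Decay of oscillation

In Sections 4 and 5 we fix an even integer $k\ge2$. Constants depend only on $n$ and $k$. Fix $a=a(n)\in(0,\frac12)$ with $[-2a,2a]\times\overline{D_a}\subset B_{1/2}$.

For a smooth function $\varphi$ on $\mathbb W$, put
$$f_\varphi=s-\varphi(w),\qquad N_\varphi=\frac{\nabla_Hf_\varphi}{|\nabla_Hf_\varphi|},\qquad H_\varphi=\operatorname{div}N_\varphi.$$
Here $|\nabla_Hf_\varphi|\ge X_1f_\varphi=1$. So $H_\varphi(s,w)$ is a smooth function of $(s,w)$ and of the first and second derivatives of $\varphi$ at $w$. It vanishes for $\varphi=0$. Its linearization in $\varphi$ at $\varphi=0$, $s=0$ is $-\Delta_0$.

Let $\mathcal P_k$ be the space of polynomials on $\mathbb W$ of weighted degree at most $k$, where $t$ has weight $2$. Let $\|P\|$ be the sum of the absolute values of the coefficients. On bounded sets, for $\|P\|\le1$,
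$$|\partial_sH_P|\le C\|P\|.\tag{4.1}$$
The group law shows that for $p\in B_1$ and $r>0$ there is $\tilde P\in\mathcal P_k$ with
$$r^{-1}f_P(p\cdot\Lambda_rq)=f_{\tilde P}(q),\qquad H_{\tilde P}(q)=rH_P(p\cdot\Lambda_rq),\qquad\|\tilde P\|\le C(r)(\|P\|+|s(p)|).\tag{4.2}$$

We say that $E$ is *$(P,\delta)$-flat in* $U$ if
$$\{f_P<-\delta\}\cap U\subset E\cap U\subset\{f_P\le\delta\}.$$
We shall use the following hypothesis on $(E,P,\delta)$, with $P\in\mathcal P_k$.

> $(\mathrm H_\eta)$: $E$ is a minimizer in $B_1$ and is $(P,\delta)$-flat in $B_1$. Moreover $\|P\|\le\eta$, $0<\delta\le\eta$, and $|H_P|\le\eta\delta$ on $B_1\cap\{|f_P|\le\delta\}$.

This hypothesis is symmetric between $E$ and its complement, by the isometric automorphism that changes the signs of $s$ and $y$.

**Lemma 4.1 (cutting).** *Let $E$ be a minimizer in $\Omega$, let $\mathcal C\Subset\Omega$ be open, and let $\varphi,\psi$ be smooth functions on $\mathbb W$. Put*
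$$O=\mathcal C\cap\{f_\varphi>\psi\},\qquad\Gamma=\mathcal C\cap\{f_\varphi=\psi\},$$
*and let $S$ be the projection of $\Gamma\cap E$ to $\mathbb W$. Assume that $E\cap O\Subset\mathcal C$, that $\mu_E(\Gamma)=0$, and that $\Gamma\cap\partial E$ has zero area. Then*
$$\mu_E(O)\le\int_S|\nabla_H(f_\varphi-\psi)|\,dw,\tag{4.3}$$
$$\frac12\int_O|\nu_E-N_\varphi|^2\,d\mu_E+\int_{E\cap O}H_\varphi\le\frac12\int_S|\nabla_H\psi|^2\,dw,\tag{4.4}$$
*where the integrands on the right are evaluated on $\Gamma$.*

Since $|\partial E\cap\Omega|=0$, the two assumptions on $\Gamma$ hold after adding almost any constant to $\psi$. We call such constants *generic*.

*Proof.* Let $G=\{f_\varphi<\psi\}$. In $\mathcal C$, the measure $D_H\chi_G$ is $-\nabla_H(f_\varphi-\psi)\,dw$ on $\Gamma$. Apply the product rule to $\chi_E^{(\tau)}\chi_G$ and let $\tau\to0$. By (F4) and the assumptions on $\Gamma$,
$$D_H\chi_{E\cap G}=\chi_GD_H\chi_E+\chi_ED_H\chi_G\quad\text{in }\mathcal C.$$
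Comparing $E$ with $E\setminus O$ gives (4.3). Testing $D_H\chi_{E\cap O}$ with $N_\varphi$ gives
$$\int_{E\cap O}H_\varphi=\int_O\langle N_\varphi,\nu_E\rangle\,d\mu_E-\int_S\langle N_\varphi,\nabla_H(f_\varphi-\psi)\rangle\,dw.$$
Combine this with (4.3). Then use $1-\langle N_\varphi,\nu_E\rangle=\frac12|\nu_E-N_\varphi|^2$ and the elementary inequality
$$|U-V|-\Big\langle\frac U{|U|},U-V\Big\rangle\le\frac{|V|^2}{2|U|},$$
with $U=\nabla_Hf_\varphi$ and $V=\nabla_H\psi$. This proves (4.4). ∎

**Proposition 4.2.** *There are $\eta_0,\theta,\rho\in(0,1)$ such that, if $(\mathrm H_{\eta_0})$ holds, then $E$ is $(P+c,(1-\theta)\delta)$-flat in $B_\rho$ for one of the constants $c=\pm\theta\delta$.*

*Proof.* Assume $(\mathrm H_\eta)$, with $\eta<a/4$ so small that $\langle N_P,X_1\rangle\ge\frac12$ in $B_1$. We use the volume-preserving coordinates $(u,w)$, where $u=f_P$. In these coordinates $X_1=\partial_u$. For $|l|<a$ and $r\le a$, define
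$$K(l,r)=\{l<u<a,\ w\in D_r\},\qquad E_l=\{w\in D_a:(l,w)\in E\},$$
$$m(l,r)=|E\cap K(l,r)|,\qquad \mathcal E(l,r)=\int_{K(l,r)}|\nu_E-N_P|^2\,d\mu_E.$$

*Step 1: energy estimates.* Let $-\delta\le l<l'\le\delta$ with $\delta-l\ge\eta\delta$, and let $0<r<R\le a$. We claim that
$$\mu_E(K(l',r))\le\frac C{R-r}\,\frac{m(l,R)}{l'-l},\qquad \mathcal E(l',r)\le\frac{C(\delta-l)^2}{(R-r)^2}\,\frac{m(l,R)}{l'-l}.\tag{4.5}$$

Choose a smooth $\zeta:\mathbb W\to[0,1]$ that vanishes on $D_r$, equals $1$ outside a compact subset of $D_R$, and has gradient at most $C/(R-r)$. Apply Lemma 4.1 with
$$\mathcal C=\{|u|<a,\ w\in D_R\},\qquad\varphi=P,\qquad\psi=c+(\delta-l)\zeta,\qquad c\in(l,l').$$
Flatness gives $E\cap O\Subset\mathcal C$. By Fubini, the corresponding sets $S_c$ satisfy $\int_l^{l'}|S_c|\,dc\le m(l,R)$. Hence $|S_c|\le m(l,R)/(l'-l)$ for some generic $c$. Also
$$\Big|\int_{E\cap O}H_P\Big|\le\eta\delta\,m(l,R)\le(\delta-l)^2\,\frac{m(l,R)}{l'-l}.$$
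Since $K(l',r)\subset O$, (4.5) follows.

*Step 2: slicing.* We have $\partial_u\chi_E=-\langle\nu_E,X_1\rangle\mu_E$. Wherever $\langle\nu_E,X_1\rangle<0$, we have $|\nu_E-N_P|\ge\frac12$. Slicing along the lines $w=\text{const}$ therefore gives, for all $l<l'$ outside a null set,
$$|E_l\cap D_r|\le\mu_E(K(l,r)),\qquad|(E_{l'}\setminus E_l)\cap D_r|\le4\,\mathcal E(l,r).\tag{4.6}$$

For $Z\in\{Y_1,X_2,\dots,Y_n\}$, the horizontal field $\tilde Z=Z-(Zu)X_1$ is bounded and orthogonal to $N_P$. Thus
$$|\tilde Z\chi_E|\le C|\nu_E-N_P|\,\mu_E.$$
These fields are tangent to the level sets of $u$. On $\{u=l\}$ they are
$$V_1=\partial_y+(l+P(w))\partial_t,\qquad(V_2,\dots,V_{2n-1})=(X_2,Y_2,\dots,X_n,Y_n).$$
For $F\subset D_a$ put $\operatorname{Per}_l(F;D_r)=\sum_i|V_i\chi_F|(D_r)$. Then
$$\int_l^{l'}\operatorname{Per}_u(E_u;D_r)\,du\le C\int_{\{l<u<l',\ w\in D_r\}}|\nu_E-N_P|\,d\mu_E.\tag{4.7}$$
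Indeed, $\tilde Z\chi_E^{(\tau)}-(\tilde Z\chi_E)^{(\tau)}\to0$ in $L^1_{\rm loc}$, because $Zu$ is continuous. So (4.7) follows from Fubini's theorem for $\chi_E^{(\tau)}$, lower semicontinuity on slices, and Fatou's lemma.

*Step 3: isoperimetry on slices.* Let $F\subset D_a$ be measurable, and let $0<r<R\le a$. For a small constant $c_0$ and $0<\tau\le c_0(R-r)^2$, we claim that
$$\tau^{-2n}\int_{D_r}\int_{|w'-w|<\tau}|\chi_F(w')-\chi_F(w)|\,dw'\,dw\le C\tau^{1/2}\operatorname{Per}_l(F;D_R).\tag{4.8}$$

For $b\in\mathbb R^{2n}$, consider the composition of flows
$$\Phi_b=e^{b_1V_1}\circ\dots\circ e^{b_{2n-1}V_{2n-1}}\circ e^{b_{2n}\partial_t}.$$
The frame $(V_1,\dots,V_{2n-1},\partial_t)$ has determinant $1$ and uniformly bounded derivatives. By the inverse function theorem, $b\mapsto\Phi_b(w)$ maps $\{|b|<C\tau\}$ onto a set containing $\{|w'-w|<\tau\}$, with bounded Jacobian. So the left side of (4.8) is at most
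$$C\sup_{|b|<C\tau}\|\chi_F\circ\Phi_b-\chi_F\|_{L^1(D_r)}.$$

Here we use $n\ge2$: the map $e^{b_{2n}\partial_t}$ is a composition of four flows of $\pm X_2,\pm Y_2$, each for time $|b_{2n}|^{1/2}$. Thus $\Phi_b$ is a composition of $2n+3$ flows of the fields $\pm V_i$, for times at most $C\tau^{1/2}$. If $c_0$ is small, the trajectories from $D_r$ stay in $D_R$, and all Jacobians lie in $[\frac12,2]$. Each flow changes $\chi_F$ in $L^1$ by at most $C\tau^{1/2}|V_i\chi_F|(D_R)$. This proves (4.8).

We draw two consequences. Fix $r_*\le a/4$ with $2r_*\le c_0(a/4)^2$. Taking $r=r_*$, $R=a/2$ and $\tau=2r_*$ gives
$$|F\cap D_{r_*}|\,|D_{r_*}\setminus F|\le C\operatorname{Per}_l(F;D_{a/2}).\tag{4.9}$$
Next let $v=|F\cap D_R|\le1$. Restricting the outer integral in (4.8) to $F$ gives
$$|F\cap D_r|\le C\tau^{1/2}\operatorname{Per}_l(F;D_R)+C\tau^{-2n}v^2.$$
With $\tau=c_0(R-r)^2v^{1/(4n)}$ and $\kappa=1/(8n)$, we obtain
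$$|F\cap D_r|\le C(R-r)^{-4n}\,v^\kappa\big(\operatorname{Per}_l(F;D_R)+v\big).\tag{4.10}$$

*Step 4: a layer of small measure.* We claim there is $c_1>0$ such that, for $2\eta\delta\le h\le\delta$,
$$m(\delta-h,r_*)\le c_1h\quad\Longrightarrow\quad E\cap K(\delta-h/2,r_*/2)=\emptyset.\tag{4.11}$$
Put
$$l_i=\delta-\tfrac h2(1+2^{-i}),\qquad r_i=\tfrac{r_*}2(1+2^{-i}),\qquad m_i=m(l_i,r_i)/h.$$
By (4.5),
$$\mu_E(K(l_{i+1},r_{i+1}))\le C^{i+1}m_i,\qquad\mathcal E(l_{i+1},r_{i+1})\le C^{i+1}h^2m_i.$$
By (4.6), $|E_u\cap D_{r_{i+1}}|\le C^{i+1}m_i$ for almost every $u>l_{i+1}$. By (4.7) and Cauchy–Schwarz,
$$\int_{l_{i+1}}^\delta\operatorname{Per}_u(E_u;D_{r_{i+1}})\,du\le C^{i+1}h\,m_i.$$
Apply (4.10) to $E_u$ with radii $r_{i+2}<r_{i+1}$, and integrate over $u\in(l_{i+1},\delta)$. With a larger $C$, this gives
$$m_{i+2}\le C^{i+1}m_i^{1+\kappa}.$$
Hence $m_{2i}\to0$ if $m_0\le c_1$ and $c_1$ is small. The open set in (4.11) then has measure zero, so it is empty.

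*Step 5: finding such a layer.* By (4.5) with $l=-\delta$ and $l'=-\delta/2$,
$$\mu_E(K(-\delta/2,a/2))\le C,\qquad\mathcal E(-\delta/2,a/2)\le C\delta^2.\tag{4.12}$$
Let $v(l)=|E_l\cap D_{r_*}|$. By (4.6), outside a null set of levels,
$$v(l')\le v(l)+C\delta^2\qquad\text{for }-\delta/2<l<l'.\tag{4.13}$$

Choose a non-exceptional level $\bar l\in(-\delta/2,\delta/2)$. By the symmetry with the complement, we may assume $v(\bar l)\le\frac12|D_{r_*}|$. For small $\eta$, (4.13) gives $v(l)\le\frac34|D_{r_*}|$ for almost every $l>\delta/2$. For these $l$, (4.9) gives
$$v(l)\le C\operatorname{Per}_l(E_l;D_{a/2}).$$

Let $I$ be a large integer and assume $\eta\le2^{-I-2}$. The layers
$$\{\delta-h<u<\delta-h/2,\ w\in D_{a/2}\},\qquad h=2^{-i}\delta,\quad1\le i\le I,$$
are disjoint. By (4.12), one of them has $\mu_E$-measure at most $C/I$. Fix the corresponding $h$. By (4.5) with $l=\delta-2h$ and $l'=\delta-h$, we have $\mathcal E(\delta-h,a/2)\le Ch^2$. So (4.7) and Cauchy–Schwarz give
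$$\int_{\delta-h}^{\delta-h/2}v(l)\,dl\le ChI^{-1/2}.$$
By (4.13), $v(l)\le CI^{-1/2}+C\delta^2$ for almost every $l>\delta-h/2$.

Choose $I$, and then $\eta_0$, so that this is at most $c_1$. Then (4.11), applied with $h/2$, shows that $E\cap K(\delta-h/4,r_*/2)=\emptyset$. The proposition follows with $\theta=2^{-I-3}$ and any $\rho$ such that $B_\rho\subset(-a/2,a/2)\times D_{r_*/2}$. ∎

## 5. Improvement of flatness

**Lemma 5.1 (harmonic limit).** *Let $(E_j,P_j,\delta_j)$ satisfy $(\mathrm H_{\eta_j})$ with $\eta_j\to0$. After passing to a subsequence, there are numbers $e_j\to0$ and a function $\phi\in C^\infty(D_a)$, with $|\phi|\le1$ and $\Delta_0\phi=0$, such that in $(-a,a)\times D_a$*
$$\{f_{P_j}<\delta_j(\phi-e_j)\}\subset E_j\subset\{f_{P_j}\le\delta_j(\phi+e_j)\}.\tag{5.1}$$

*Proof.* Consider the compact sets
$$\Gamma_j=\{(f_{P_j}(p)/\delta_j,\,w):\ p=(s,w)\in\partial E_j,\ |s|\le a,\ w\in\overline{D_a}\}\subset[-1,1]\times\overline{D_a}.$$
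They project onto $\overline{D_a}$. A subsequence converges in the Hausdorff distance to a compact set $\Gamma$.

Let $p_j,q_j\in\partial E_j$ tend to the same point $(0,w)$, with $w\in\overline{D_a}$, and fix an integer $i$. For large $j$ we can apply Proposition 4.2 successively, after rescaling, in the balls $B_{\rho^l/2}(p_j)$, $l=0,\dots,i-1$. Indeed, the successive slabs are nested. By (4.2), each rescaled triple therefore satisfies $(\mathrm H_{C(i)\eta_j})$. It follows that
$$|f_{P_j}(p_j)-f_{P_j}(q_j)|\le2(1-\theta)^i\delta_j\qquad\text{for large }j.$$
Since $i$ is arbitrary, $\Gamma$ is the graph of a function $\phi$. This function is continuous because $\Gamma$ is compact. Moving along the lines $w=\text{const}$ gives (5.1).

Suppose that $\tilde\phi$ is smooth, that $\phi-\tilde\phi$ has a strict local maximum equal to $0$ at $w_0\in D_a$, and that $\Delta_0\tilde\phi(w_0)<0$. Choose a small ball $V\Subset D_a$ about $w_0$ and $\tau>0$ such that $\Delta_0\tilde\phi\le-\tau$ on $V$ and $\phi-\tilde\phi\le-3\tau$ near $\partial V$. Apply Lemma 4.1 with
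$$\mathcal C=(-a,a)\times V,\qquad\varphi=P_j+\delta_j\tilde\phi,$$
and with $\psi$ a generic constant in $(-2\tau\delta_j,-\tau\delta_j)$.

By (5.1), for large $j$ the open set $E_j\cap O$ is nonempty and compactly contained in $\mathcal C$. On this set $|f_{P_j}|\le C(\tilde\phi)\delta_j$. So $H_{P_j}=o(\delta_j)$ there, by $(\mathrm H_{\eta_j})$ and (4.1). Hence
$$H_\varphi=H_{P_j}-\delta_j\Delta_0\tilde\phi+o(\delta_j)>0\quad\text{on }E_j\cap O.$$
This contradicts (4.4), whose right side is zero. So no such $\tilde\phi$ exists.

Now let $V\Subset D_a$ belong to the basis in (F5), and let $h$ solve $\Delta_0h=0$ in $V$ with $h=\phi$ on $\partial V$. If $\phi>h$ somewhere, then for small $\tau>0$ the function $\phi-h+\tau y^2$ has an interior maximum point $w_0$. The function
$$\tilde\phi=h-\tau y^2+|w-w_0|^4+\text{const}$$
is then of the kind just excluded. Thus $\phi\le h$. By the symmetry with the complement, $\phi\ge h$. ∎

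For $P\in\mathcal P_k$ put $M_P(w)=H_P(P(w),w)$. Let $\mathcal J(P)\in\mathcal P_{k-2}$ be the sum of the Taylor monomials of $M_P$ at $0$ of weighted degree at most $k-2$. On bounded sets, for $\|P\|\le1$,
$$\|M_P+\Delta_0P\|_{C^k}\le C\|P\|^2.\tag{5.2}$$
The map $\mathcal J$ is smooth, with $\mathcal J(0)=0$ and $d\mathcal J(0)=-\Delta_0$.

This differential maps $\mathcal P_k$ onto $\mathcal P_{k-2}$. Indeed, write $\Delta_0=\partial_y^2+\Delta'$ and let $\mathcal I$ be double integration in $y$ from $0$. Then $\sum_{i\ge0}(-1)^i\mathcal I^{i+1}(\Delta')^i$ is a finite sum on polynomials and is a right inverse of $\Delta_0$. So $\mathcal J$ is a submersion near $0$.

**Proposition 5.2.** *There are $\eta_1,\lambda\in(0,1)$ and $C_2$ with the following property. If $(\mathrm H_{\eta_1})$ holds and $\mathcal J(P)=0$, then there is $P'\in\mathcal P_k$, with $\mathcal J(P')=0$ and $\|P'-P\|\le C_2\delta$, such that $E$ is $(P',\lambda^{k+1/2}\delta)$-flat in $B_\lambda$.*

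*Proof.* Let $\Delta_0\phi=0$ and $|\phi|\le1$ in $D_a$, and let $R\in\mathcal P_k$ be the weighted Taylor polynomial of $\phi$ at $0$. Since $\Delta_0$ is homogeneous, $\Delta_0R=0$. By (F5) there is $C_1$, independent of $\phi$, such that $\|R\|\le C_1$ and $|\phi-R|\le C_1\lambda^{k+1}$ on $B_\lambda$ whenever $B_\lambda\subset(-a,a)\times D_{a/2}$. Fix such a $\lambda$ with $C_1\lambda^{1/2}\le\frac12$, and put $C_2=C_1+1$.

If no $\eta_1$ works, take counterexamples $(E_j,P_j,\delta_j)$ with $\eta_j\to0$. Let $\phi$ be given by Lemma 5.1, and let $R$ be as above. Since $\mathcal J(P_j)=0$ and $P_j\to0$,
$$\mathcal J(P_j+\delta_jR)=-\delta_j\Delta_0R+o(\delta_j)=o(\delta_j).$$
As $\mathcal J$ is a submersion, there are $P_j'=P_j+\delta_jR+o(\delta_j)$ with $\mathcal J(P_j')=0$. By (5.1), $E_j$ is $\big(P_j',(C_1\lambda^{k+1}+o(1))\delta_j\big)$-flat in $B_\lambda$. This is a contradiction for large $j$. ∎

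**Proposition 5.3.** *There is $\omega_k>0$ such that, if a minimizer $E$ in $B_1$ is $(0,\omega)$-flat in $B_1$ with $0<\omega\le\omega_k$, then $\partial E\cap((-a,a)\times D_a)$ is the graph of a function $\varphi\in C^{k/2}(D_a)$.*

*Proof.* First assume $0\in\partial E$. Write $P^r=r^{-1}P\circ\Lambda_r$ and $r_i=\lambda^i$. Note that $M_{P^r}=rM_P\circ\Lambda_r$, so the condition $\mathcal J(P)=0$ is invariant under this scaling.

Starting from $P_0=0$, we construct $P_i\in\mathcal P_k$ such that:

- $\mathcal J(P_i)=0$;
- $E$ is $(P_i,\omega r_i^{k+1/2})$-flat in $B_{r_i}$;
- the coefficients of weighted degree $e$ of $P_{i+1}-P_i$ have absolute value at most $C_2\,\omega\,r_i^{k+1/2-e}$.

Suppose $P_0,\dots,P_i$ have been constructed. Put $P=P_i$, $r=r_i$ and $\delta=\omega r^{k-1/2}$. Summing the coefficient bounds gives $\|P\|\le C\omega$, with $C$ independent of $i$. The set $\Lambda_{1/r}E$ is $(P^r,\delta)$-flat in $B_1$. Since $0\in\partial E$, we have $|P^r(0)|\le\delta$. The other coefficients of $P^r$ are no larger than those of $P$, so $\|P^r\|\le C\omega$.

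Since $\mathcal J(P)=0$ and $\Delta_0P\in\mathcal P_{k-2}$, the function $M_P$ is the remainder in the weighted Taylor expansion of $M_P+\Delta_0P$ to degree $k-2$. By (5.2), $|M_{P^r}|\le C\omega^2r^k$ on the projection of $B_1$. By (4.1),
$$|H_{P^r}|\le C\omega^2r^k+C\omega\delta\le C\omega\delta\qquad\text{on }B_1\cap\{|f_{P^r}|\le\delta\}.$$
Thus $(\mathrm H_{\eta_1})$ holds if $\omega_k$ is small. Proposition 5.2 gives $P'$, and we define $P_{i+1}$ by $P_{i+1}^r=P'$. This completes the construction.

The polynomials $P_i$ converge to some $P_\infty$, with $\|P_\infty\|\le C\omega$ and $|P_\infty-P_i|\le C\omega r_i^{k+1/2}$ on $B_{r_i}$. Therefore
$$|f_{P_\infty}(q)|\le C\omega\,d_c(0,q)^{k+1/2}\qquad\text{for }q\in\partial E\cap B_1.$$

Now drop the assumption $0\in\partial E$. For each $p\in\partial E\cap B_{1/2}$, apply the above to $\Lambda_2(p^{-1}E)$, which is $(0,4\omega)$-flat in $B_1$. Transform back by (4.2), and use $d_c(p,q)\le C|p-q|^{1/2}$ on $B_1$. We obtain $P_p\in\mathcal P_k$, with $\|P_p\|\le C\omega$, such that
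$$|s(q)-P_p(w(q))|\le C\omega\,|p-q|^{k/2+1/4}\qquad\text{for all }p,q\in\partial E\cap B_{1/2}.\tag{5.3}$$
For $d_c(p,q)\ge\frac12$ this inequality is trivial.

In particular $s(p)=P_p(w(p))$ and $|s(q)-s(p)|\le C\omega|p-q|$. For small $\omega$ this gives $|s(q)-s(p)|\le|w(q)-w(p)|$. By flatness, each segment $(-a,a)\times\{w\}$ with $w\in D_a$ meets $\partial E$. So $\partial E\cap((-a,a)\times D_a)$ is the graph of a Lipschitz function $\varphi$.

By (5.3), at each $w\in D_a$ there is a polynomial, with uniformly bounded coefficients, that differs from $\varphi(w')$ by at most $C|w'-w|^{k/2+1/4}$. The same holds for its Euclidean Taylor polynomial of degree $k/2$ at $w$. Campanato's characterization of Hölder spaces [C] gives $\varphi\in C^{k/2,1/4}(D_a)$. ∎

**Proof of Theorem 3.** Take $\delta_0=\omega_2$. Then $\varphi$ is $C^1$, and its graph is non-characteristic because $X_1$ is transversal to it. So the blow-up of $E$ at each point of the graph is a vertical half-space.

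Fix such a point and an even $k$. By (F2), after a translation, a dilation and an isometric automorphism, $E$ is $(0,\omega_k)$-flat in $B_1$. By Proposition 5.3, the graph is a $C^{k/2}$ hypersurface near that point. Since $k$ is arbitrary, $\varphi\in C^\infty$. ∎

## 6. Proof of Theorem 1

**Part 1.** Let $p\in\partial^*E$. By (F3) and (F2), Theorem 3 applies at a small scale about $p$. So $\partial E$ is smooth and non-characteristic near $p$, and all nearby boundary points belong to $\partial^*E$.

The same argument gives the following closure property for minimizers:
$$E_j\to E,\quad p_j\in\operatorname{Sing}E_j,\quad p_j\to p\in\Omega\quad\Longrightarrow\quad p\in\operatorname{Sing}E.\tag{6.1}$$
Indeed, $p\in\partial E$ by (F2). If $p\in\partial^*E$, then Theorem 3 applies to $E_j$ for all large $j$ at one fixed scale about $p$. This contradicts $p_j\to p$.

**Part 3.** By Theorem 2, $T\chi_E$ is a Radon measure. Each coordinate derivative is a smooth linear combination of $T$ and the horizontal fields. Hence $\chi_E\in BV_{\rm loc}(\Omega)$.

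**Part 2.** We adapt Federer's blow-up argument. Let $2<\beta<3-\frac2{n+1}$, and put $d=2n+1-\beta$ and $S=\operatorname{Sing}E$. It suffices to prove $\mathcal H^d(S)=0$.

By Theorem 2, $\mathfrak m=|\Theta_E|^\beta\mu_E$ is a Radon measure. By (F3), $\mathfrak m(S)=0$. Suppose $\mathcal H^d(S)>0$. By the density theorems in metric spaces [F, 2.10.19], there is $p\in S$ with
$$\lim_{r\to0}r^{-d}\,\mathfrak m(B_r(p))=0,\qquad\limsup_{r\to0}r^{-d}\,\mathcal H^d_\infty\big(S\cap\overline{B_r(p)}\big)>0.$$

Choose $r_j\to0$ realizing the upper limit and such that $E_j=\Lambda_{1/r_j}(p^{-1}E)$ converges to a minimizer $E_0$ in $\mathbb H^n$. By (6.1), each open cover of $\operatorname{Sing}E_0\cap\overline{B_1}$ also covers $\operatorname{Sing}E_j\cap\overline{B_1}$ for large $j$. Hence
$$\mathcal H^d(\operatorname{Sing}E_0)>0.\tag{6.2}$$

On the other hand, Hölder's inequality and (F1) give
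$$|T\chi_E|(B_r(p))\le\mathfrak m(B_r(p))^{1/\beta}\,\mu_E(B_r(p))^{1-1/\beta}=o(r^{2n}).$$
For each $R$, it follows that
$$|T\chi_{E_j}|(B_R)=r_j^{-2n}\,|T\chi_E|(B_{Rr_j}(p))\to0.$$
Thus $T\chi_{E_0}=0$. That is, $E_0=F\times\mathbb R$, where $F\subset\mathbb R^{2n}$ and $\mathbb R$ is the $t$-axis. Moreover $\mu_{E_0}=|D\chi_F|\otimes dt$.

The set $F$ locally minimizes the Euclidean perimeter. Otherwise, replace $F$ by a better compactly supported competitor for $|t|<L$. The gain is proportional to $L$, while the cost on $\{t=\pm L\}$ is bounded independently of $L$. For large $L$ this contradicts the minimality of $E_0$.

By the theorems of De Giorgi, Simons and Federer [Ma, Part III], $\partial F$ is smooth outside a closed set $S_F$. This set is empty for $n\le3$, and otherwise has Euclidean dimension at most $2n-8$. Smooth vertical hypersurfaces are non-characteristic, so $\operatorname{Sing}E_0\subset S_F\times\mathbb R$.

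Locally, the product of a Euclidean ball of radius $r\le1$ with a unit $t$-interval is covered by $Cr^{-2}$ balls of $d_c$-radius $Cr$. Therefore $\operatorname{Sing}E_0$ is empty or has dimension at most $2n-6<d$. This contradicts (6.2). ∎
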